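# The symplectic cone of a smooth surface in $\mathbb{CP}^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb{CP}^3$ be a smooth surface of degree at least 5, with canonical class $K$. We prove that $\alpha\in H^2(X,\mathbb R)$ contains an orientation-compatible symplectic form if and only if $\alpha^2>0$ and $\alpha\cdot K\neq0$. This proves T.-J. Li's symplectic cone conjecture for these surfaces. We also prove Hamilton's closure version of the conjecture for all complete intersection surfaces of general type. As in Kapovich's proof of Haupt's theorem, Ratner's theorem reduces the problem to rational classes. We treat those by smoothing singular surfaces built from K3 surfaces.

## 1. Introduction

The *symplectic cone* $\mathcal C_X\subset H^2(X,\mathbb R)$ of a closed oriented 4-manifold is the set of classes of symplectic forms compatible with the orientation.

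Suppose $X$ is a minimal Kähler surface with $b^+>1$ and non-torsion canonical class $K$. Every such symplectic form has canonical class $\pm K$ and pairs positively with its own canonical class [Ta, FM]. Hence
$$\mathcal C_X\subset\{\alpha:\ \alpha^2>0,\ \alpha\cdot K\ne0\}.\tag{1}$$
**Li's conjecture** ([Li, Question 4.9], [DL, Conjecture 1.3]) says that (1) is an equality. A weaker conjecture of Hamilton ([Ha], [DL, Conjecture 1.4]) says that the left side is dense in the right side.

**Previous results.** Li and Liu determined the cone when $b^+=1$ [LL]. It is also known for minimal Kähler surfaces of Kodaira dimension 0 (see [Li]). Hamilton proved his conjecture for the elliptic surfaces $E(2m)$ [Ha]. Dorfmeister and Li proved Li's conjecture for surfaces of Kodaira dimension 1 with positive Euler number [DL].

For surfaces of general type with $b^+>1$ there are partial constructions. One can add the real part of a holomorphic 2-form to a Kähler form [Dr, LZ] (see [LN] for recent work on such forms). One can also cross certain walls of the Kähler cone [LU]. To my knowledge, neither conjecture was known for any surface of general type with $b^+>1$.

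**Theorem A.** *Let $X\subset\mathbb{CP}^3$ be a smooth surface of degree $d\ge5$. Then*
$$\mathcal C_X=\{\alpha\in H^2(X,\mathbb R):\ \alpha^2>0,\ \alpha\cdot K\neq0\}.$$
*More precisely, each class with $\alpha^2>0$ and $\alpha\cdot K>0$ contains a form $\omega+\operatorname{Re}\Omega$, where $\omega$ is Kähler and $\Omega$ is a holomorphic 2-form for a complex structure deformation equivalent to the given one.*

The cases $d\le4$ are covered by [LL, Li], so the symplectic cone is now determined for every smooth surface in $\mathbb{CP}^3$.

**Theorem B.** *Let $X$ be a smooth complete intersection surface of general type. Suppose $\alpha^2>0$, $\alpha\cdot K\neq0$, and $\alpha$ lies in no rational 2-plane containing $K$. Then $\alpha\in\mathcal C_X$. In particular $\overline{\mathcal C_X}=\{\alpha:\alpha^2\ge0\}$, so Hamilton's conjecture holds for $X$.*

**Method.** We follow the scheme of Kapovich [K]. The set of realizable classes is open and invariant under an arithmetic group. Ratner's theorem leaves only special orbits, and these are handled by direct constructions. Entov and Verbitsky used Ratner's theorem in a similar way for symplectic packings of tori and hyperkähler manifolds [EV].

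Here the special orbits are those of rational classes, and they require most of the work. We show that each of them comes from the transcendental cohomology of a K3 surface, through a singular surface of degree $d$. We can then use surjectivity of the K3 period map.

## 2. A numerical criterion

For a compact Kähler surface $Y$, let $P_Y\subset H^2(Y,\mathbb R)$ be the positive definite space of real parts of holomorphic 2-forms. Let $\nu_Y(\xi)$ be the square of the orthogonal projection of $\xi$ to $P_Y$. With $\|\Omega\|^2=\int\operatorname{Re}\Omega\wedge\operatorname{Re}\Omega$, we have
$$\sqrt{\nu_Y(\xi)}=\max\{\xi\cdot[\operatorname{Re}\Omega]:\ \Omega\text{ holomorphic},\ \|\Omega\|\le1\}.\tag{2}$$
In particular $\sqrt{\nu_Y}$ is a seminorm.

In Sections 2 and 3, $X$ is a smooth complete intersection surface of general type. Its hyperplane class $H$ is primitive, and $K$ is a positive multiple of $H$. Put $L=H^\perp\subset H^2(X,\mathbb Z)$. This lattice is even because $K$ is characteristic.

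The signature of $L$ is $(2p_g,h^{1,1}-1)$, and both entries are at least 4. Indeed $p_g\ge4$, and the Bogomolov–Miyaoka–Yau inequality gives $h^{1,1}=10\chi(\mathcal O_X)-K^2\ge\chi(\mathcal O_X)\ge5$.

Let $G$ be the identity component of $SO(L_{\mathbb R})$. Let $\Gamma$ be the group of isometries of $H^2(X,\mathbb Z)$ that fix $H$ and restrict to elements of $G$. It is an arithmetic lattice in $G$. We use three known theorems.

- **Monodromy** [Be, Eb]. The monodromy group of the family of smooth complete intersections of the multidegree of $X$ contains $\Gamma$.
- **Noether–Lefschetz** [De]. A very general member of this family has Picard number one.
- **Buchdahl–Lamari** [Bu, La]. On a compact Kähler surface, a real $(1,1)$-class is Kähler if it has positive square and pairs positively with some Kähler class and with every curve.

A *marked surface* is a member $X'$ of the family, together with a diffeomorphism $X\to X'$ obtained by parallel transport along a path in the connected parameter space. We use the marking to identify cohomology groups. For $\beta\in L_{\mathbb R}$ put
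$$\mu(\beta)=\inf\{\nu_{X'}(\beta):X'\text{ a marked surface}\}.$$
This function is $\Gamma$-invariant, and $\mu(s\beta)=s^2\mu(\beta)$. Call $\beta$ **good** if
$$\mu(\beta)\le\max(\beta^2,0).$$
Real multiples of good vectors are good.

**Lemma 1.** *Let $\alpha=sH+\beta$ with $s\neq0$, $\beta$ good and $\alpha^2>0$. Then $\alpha\in\mathcal C_X$. If $s>0$, then $\alpha$ contains a form $\omega+\operatorname{Re}\Omega$ as in Theorem A.*

*Proof.* Since $\mathcal C_X=-\mathcal C_X$, we may assume $s>0$. We have $\alpha^2=s^2H^2+\beta^2>\max(\beta^2,0)$. Hence some marked surface satisfies
$$\nu_{X'}(\alpha)=\nu_{X'}(\beta)<\alpha^2.$$
This is an open condition on $X'$, so we may assume that $X'$ has Picard number one.

Write $\alpha=\kappa+[\operatorname{Re}\Omega]$ with $\kappa$ of type $(1,1)$. Then $\kappa^2=\alpha^2-\nu_{X'}(\alpha)>0$ and $\kappa\cdot H>0$. The class of every curve is a positive multiple of $H$, so $\kappa$ contains a Kähler form $\omega$. Finally,
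$$(\omega+\operatorname{Re}\Omega)^2=\omega^2+\tfrac12\Omega\wedge\overline\Omega$$
is everywhere positive. ∎

## 3. Irrational classes

**Proposition 2.** *If $\beta\in L_{\mathbb R}$ is not a real multiple of a rational vector, then $\beta$ is good.*

*Proof.* Let $J$ be the identity component of the stabilizer of $\beta$ in $G$. It is generated by unipotent one-parameter subgroups, and its fixed space in $L_{\mathbb R}$ is $\mathbb R\beta$. By Ratner's theorem [R], $\overline{\Gamma J}=\Gamma F$ for a closed connected subgroup $F\supset J$ in which $\Gamma\cap F$ is a lattice.

We first show that $F$ is $J$ or $G$. If $\beta^2\neq0$, this holds because $\mathfrak g/\mathfrak j\cong\beta^\perp$ is an irreducible $\mathfrak j$-module. If $\beta^2=0$, put $V=\beta^\perp/\mathbb R\beta$. Then
$$\mathfrak g=V_-\oplus\mathbb R\oplus\mathfrak{so}(V)\oplus V_+,\qquad \mathfrak j=\mathfrak{so}(V)\oplus V_+,$$
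where $V_\pm$ are copies of the irreducible $\mathfrak{so}(V)$-module $V$. Together they generate $\mathfrak g$. So the only strictly intermediate subalgebra is the parabolic $\mathbb R\oplus\mathfrak j$. Its group is not unimodular and therefore has no lattice.

Suppose $F=J$, and let $x$ be a vector fixed by $\Gamma\cap J$. The orbit $Jx$ carries a $J$-invariant probability measure of full support. Orbits of a unipotent one-parameter subgroup in $L_{\mathbb R}$ are polynomial curves, so they are recurrent only if they are constant. By Poincaré recurrence, every such subgroup of $J$ fixes $Jx$ pointwise. Thus $J$ fixes $x$. The fixed space of $\Gamma\cap J$ is therefore $\mathbb R\beta$. But this fixed space is rational, a contradiction.

So $F=G$, and $\Gamma\beta$ is dense in $G\beta=\{x\neq0:x^2=\beta^2\}$. The infimum of $\nu_X$ on this quadric is at most $\max(\beta^2,0)$. To see this, take $x\in P_X$ if $\beta^2>0$, take $x\perp P_X$ if $\beta^2<0$, and let $x\to0$ if $\beta^2=0$. Since $\mu(\beta)\le\nu_X(g\beta)$ for all $g\in\Gamma$, the vector $\beta$ is good. ∎

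Lemma 1 and Proposition 2 prove **Theorem B**.

From now on $X\subset\mathbb P^3$ has degree $d\ge5$. For Theorem A it remains to prove that rational vectors are good.

## 4. Transferring classes from a singular surface

Let $f:Y\to X_0\subset\mathbb P^3$ be a birational morphism from a smooth projective surface onto a surface of degree $d$. Let $\Sigma\subset X_0$ be the smallest Zariski closed set outside which $f$ is an isomorphism. We write $H$ also for the pullback of the hyperplane class to $Y$.

Choose smooth surfaces $X_1,X_2,\dots$ of degree $d$ whose equations converge to that of $X_0$. Choose an open neighbourhood $\mathcal U\subset\mathbb P^3$ that deformation retracts onto $X_0$. For large $t$ we have $X_t\subset\mathcal U$. Thus a class $\xi\in H^2(X_0)=H^2(\mathcal U)$ restricts to a class $\xi_t\in H^2(X_t)$. This operation preserves integrality and the hyperplane class.

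**Lemma 3.** *For $\xi,\xi'\in H^2(X_0,\mathbb R)$:*

1. *$\xi_t\cdot\xi'_t=f^*\xi\cdot f^*\xi'$ for large $t$;*
2. *$\limsup_t\nu_{X_t}(\xi_t)\le\nu_Y(f^*\xi)$.*

*Proof.* Represent $\xi,\xi'$ by closed forms $\eta,\eta'$ on $\mathcal U$. They are bounded near $X_0$ in the Fubini–Study metric.

Let $V$ be a relatively compact open subset of the smooth surface $X_0\setminus\Sigma$. By the implicit function theorem, for large $t$ the surface $X_t$ contains a graph $V_t$ over $V$, and these graphs converge smoothly to $V$. All surfaces of degree $d$ have the same volume. Therefore
$$\operatorname{vol}(X_t\setminus V_t)\longrightarrow\operatorname{vol}(X_0\setminus V),\tag{3}$$
and the right side can be made arbitrarily small by enlarging $V$.

It follows that $\int_{X_t}\eta\wedge\eta'\to\int_Yf^*\eta\wedge f^*\eta'$. For integral classes these numbers are integers, so they are eventually equal. Part 1 follows by bilinearity.

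For part 2, pass to a subsequence realizing the upper limit, and choose forms $\Omega_t$ attaining the maximum in (2) for $\xi_t$. Near each point of $X_0\setminus\Sigma$, the surfaces $X_t$ are converging holomorphic graphs over a bidisc, and the coefficients of $\Omega_t$ are bounded in $L^2$. By Montel's theorem, a subsequence converges locally smoothly to a holomorphic 2-form $\Omega$ on $X_0\setminus\Sigma$ with $\|\Omega\|\le1$. Square-integrable holomorphic forms of top degree extend across proper analytic subsets, so $f^*\Omega$ extends holomorphically to $Y$.

The form $\operatorname{Re}\Omega_t$ is self-dual, so its $L^2$-norm is $\|\Omega_t\|\le1$. By Cauchy–Schwarz,
$$\Big|\int_{X_t\setminus V_t}\eta\wedge\operatorname{Re}\Omega_t\Big|\le c\,\operatorname{vol}(X_t\setminus V_t)^{1/2},$$
with $c$ independent of $t$ and $V$. Together with (3), this gives
$$\sqrt{\nu_{X_t}(\xi_t)}=\int_{X_t}\eta\wedge\operatorname{Re}\Omega_t\longrightarrow\int_Yf^*\eta\wedge\operatorname{Re}f^*\Omega\le\sqrt{\nu_Y(f^*\xi)}.\qquad∎$$

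Call $f$ **admissible** if every irreducible curve in $\Sigma$ has degree divisible by $d$.

**Lemma 4.** *Let $f$ be admissible, $D\in H^2(Y,\mathbb Z)$ and $r\in\mathbb Z$. Suppose $D\cdot\Theta=\frac rd\,H\cdot\Theta$ for every curve $\Theta\subset Y$. Then $D\in f^*H^2(X_0,\mathbb Z)$.*

*Proof.* Put $\Delta=f^{-1}(\Sigma)$. The map $f$ induces an isomorphism $H^*(X_0,\Sigma)\cong H^*(Y,\Delta)$. Hence there is an exact Mayer–Vietoris sequence with integer coefficients
$$H^2(X_0)\to H^2(Y)\oplus H^2(\Sigma)\to H^2(\Delta).$$
Classes in $H^2(\Sigma)$ and $H^2(\Delta)$ are specified freely by their degrees on the one-dimensional irreducible components. By admissibility there is $\sigma\in H^2(\Sigma,\mathbb Z)$ of degree $\frac rd\deg\Sigma_j$ on each such component $\Sigma_j$. Then $f^*\sigma=D|_\Delta$, so $(D,\sigma)$ comes from $H^2(X_0,\mathbb Z)$. ∎

## 5. Singular surfaces of degree $d$ from K3 surfaces

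Put $k=1$ if $d$ is even and $k=2$ if $d$ is odd.

**Proposition 5.** *Let $r,m$ be integers with $m\equiv dr\pmod2$. There exist an even lattice $N$ of signature $(1,\rho-1)$ with $\rho\le6$, a homomorphism $\lambda:N\to\mathbb Z$, and an even integer $m'$ with the following property.*

*Let $S$ be a K3 surface with Néron–Severi lattice $NS(S)=N$. After changing this identification by $\pm1$ and by reflections in $(-2)$-vectors, there are a smooth projective surface $Y$, a finite morphism $\pi:Y\to S$ of degree $k$, and a morphism $f:Y\to\mathbb P^3$ such that:*

*(a) $f$ is an admissible birational morphism onto a surface of degree $d$.*

*(b) Suppose $A\in H^2(S,\mathbb Z)$ satisfies $A^2=m'$ and $A\cdot x=\lambda(x)$ for all $x\in N$. Let $\gamma$ be the orthogonal projection of $A$ to $N^\perp\otimes\mathbb Q$. Then $\pi^*\gamma+\frac rdH$ is integral and has square $m$.*

We use Saint-Donat's criteria [SD]. Let $M$ be a nef class on a K3 surface with $M^2>0$, and let $\Theta$ range over the irreducible curves of square zero.

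- If $M\cdot\Theta>1$ for all $\Theta$, then $|M|$ is base point free.
- If $M$ is ample and primitive, $M^2\ge4$, and $M\cdot\Theta>2$ for all $\Theta$, then $M$ is very ample.

### 5.1. Proof for even $d$

Let $N=\mathbb ZH$ with $H^2=d$. After a change of sign, $H$ is very ample. Take $Y=S$, $\pi=\mathrm{id}$, and let $f$ be a general projection of $S\subset\mathbb P^{d/2+1}$ to $\mathbb P^3$.

A general projection to $\mathbb P^3$ of a smooth nondegenerate surface in a projective space of dimension at least 4 is birational onto a surface with ordinary singularities. It is an isomorphism away from the double curve. By Franchetta's theorem, the double curve is irreducible unless the surface is a Veronese surface. See [CF, §2] for these statements.

So $\Sigma$ is an irreducible curve. A general plane section of $X_0$ is a curve of geometric genus $d/2+1$ with $\deg\Sigma$ nodes. Hence
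$$\deg\Sigma=\frac{(d-1)(d-2)}2-\Big(\frac d2+1\Big)=d\cdot\frac{d-4}2 .$$
This proves (a). For (b), take $\lambda(H)=r$ and $m'=m$. Then $\gamma+\frac rdH=A$.

### 5.2. Proof for odd $d$

We use double covers branched along a curve and some $(-2)$-curves, in the spirit of Todorov's construction [To].

**Step 1: the lattice.** The lattice $N$ has a basis consisting of a vector $M$ and the simple roots of a negative definite root lattice $R$.

- If $d\ge7$, choose $n\in\{3,5\}$ with $n\equiv d\pmod4$. The simple roots are mutually orthogonal vectors $E_1,\dots,E_n$ with $M\cdot E_i=1$. Put $W=0$.
- If $d=5$, put $n=1$. The simple roots are $E_1$, with $M\cdot E_1=1$, and an $A_3$-chain $E_2,C,E_3$ orthogonal to $M$ and $E_1$. Thus $E_2\cdot C=C\cdot E_3=1$ and $E_2\cdot E_3=0$. Put $W=E_2+2C+E_3$, so that $W^2=-4$ and $W\cdot E_i=0$ for all $i$.

In both cases set $M^2=(d-n)/2$, a positive even integer, and put
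$$E=E_1+\dots+E_n,\qquad B=2M+E.$$
Then $B\cdot R=0$, $B\cdot M=d$ and $B^2=2d$. So $N$ has the required signature, $B\cdot N=d\mathbb Z$, and the orthogonal complement of $B$ in $N$ is $R$.

Perturb $B$ slightly to a real class that is positive on the simple roots. Using $\pm1$ and reflections, arrange that this class lies in the ample cone of $S$. Then $B$ is nef, and the irreducible curves orthogonal to $B$ are exactly the simple roots. Call them the *root curves*, and let $S^\circ$ be their complement.

**Step 2: linear systems.** Let $\Theta$ be an irreducible curve that is not a root curve. Then $\Theta=\frac c2B+\Theta'$ with an integer $c\ge1$ and $\Theta'\in R_{\mathbb Q}$. We have $-\Theta'^2=c^2d/2-\Theta^2$ and $\Theta^2\ge-2$. If $Z\in R$ has $Z^2=-2j$, Cauchy–Schwarz in $R$ gives
$$(B-Z)\cdot\Theta\ \ge\ \begin{cases}c\,\big(d-\sqrt{j(d+4)}\big)&\text{always},\\ c\,\big(d-\sqrt{jd}\big)&\text{if }\Theta^2=0.\end{cases}\tag{4}$$

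Take $Z=E$, so that $j=n$ and $B-Z=2M$. In all our cases $n(d+4)<d^2$, so $M\cdot\Theta>0$. Thus $M$ is nef, and it is ample if $d\ge7$. If $\Theta^2=0$, then
$$2M\cdot\Theta\ge d-\sqrt{nd}>\frac{d-n}2=M^2 .$$
Hence $|M|$ is base point free, and $M$ is very ample if $M^2\ge4$.

The system $|B-W|$ is also base point free. For $d\ge7$ this follows from $B\cdot\Theta\ge d$. For $d=5$, the class $B-W$ has square 6 and is nonnegative on the root curves. On the other curves, apply (4) with $Z=W$ and $j=2$, using $5-\sqrt{18}>0$ and $5-\sqrt{10}>1$.

**Step 3: the morphisms.** Choose $x_0,x_1,x_2\in H^0(M)$ without common zeros. They define a morphism $\varphi:S\to\mathbb P^2$ of degree $M^2$ that can contract only root curves.

Let $B_0\in|B-W|$ be general. It is smooth and disjoint from all the $E_i$. Let $e\in H^0(E)$ and $u\in H^0(B)$ be sections with divisors $E$ and $B_0+W$.

Let $Y$ be the normalization of the surface $w^2=eu$ in the total space of $\mathcal O_S(M+E)$. Then $\pi:Y\to S$ is a double cover branched along the smooth divisor $B_0+\sum_iE_i$. This sum includes $E_2$ and $E_3$ when $d=5$. Thus $Y$ is smooth and connected, and every $\pi^*E_i$ is twice a curve. Write $\pi^*E=2\tilde E$.

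The section $u$ has no zeros on $E$. So the four sections $ex_0,ex_1,ex_2,w$ of $\pi^*\mathcal O_S(M+E)$ have common zero scheme $\tilde E$. They define a morphism $f:Y\to\mathbb P^3$ with $H=\pi^*(M+E)-\tilde E$. Therefore
$$2H=\pi^*B,\qquad H^2=d.\tag{5}$$

**Step 4: proof of (a).** We claim that all but finitely many fibres of $f$ have at most two points.

By (5), the preimages of the root curves are contracted, so it suffices to work over $S^\circ$. There a point $y$ is determined by $\pi(y)$ and $f(y)$. Three distinct points in a fibre of $f$ therefore give three distinct points of $S^\circ$ in one fibre of $\varphi$, at which $u/(ex_i^2)$ takes the same value. Here $i$ is any index with $x_i\neq0$ on that fibre.

If $M^2=2$, no fibre of $\varphi$ contains three points of $S^\circ$.

If $M^2\ge4$, then $W=0$, $\varphi$ is finite, and $M$ is very ample. The subspace $e\cdot\operatorname{Sym}^2H^0(M)$ of $H^0(B)$ then takes arbitrary values at any three distinct points of $S^\circ$. So each triple imposes two independent linear conditions on $u$. The triples lying in a fibre of $\varphi$ form a variety of dimension at most two. The incidence variety of pairs (triple, $u$) thus has dimension at most $\dim H^0(B)$, and a general $u$ admits only finitely many triples. This proves the claim.

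Now $\deg f\le2$, and $\deg f$ divides the odd number $H^2=d$. So $f$ is birational onto a surface $X_0$ of degree $d$.

Any irreducible curve $\Sigma_j\subset X_0$ is the image of an irreducible curve $\Theta\subset Y$, which covers it with degree $\ell\in\{1,2\}$. By (5),
$$2\ell\deg\Sigma_j=2H\cdot\Theta=B\cdot\pi_*\Theta\in d\mathbb Z.$$
Since $d$ is odd, $f$ is admissible.

**Step 5: proof of (b).** Write $r=2g+a$ with $a\in\{0,1\}$. Since $m\equiv a\pmod2$, we can write
$$m=2m'+a+2b,\qquad b\in\{0,1\},\quad m'\text{ even}.$$
Define $\lambda(M)=g$, $\lambda(E_1)=a$, $\lambda(E_2)=b$, $\lambda(E_3)=-b$, and let $\lambda$ vanish on the other basis vectors.

Let $A$ be as in (b), and put $Z=aE_1+bE_2-bE_3$. The class $A+Z/2$ is orthogonal to $R$ and pairs to $r$ with $B$. Hence $A+Z/2=\gamma+\frac r{2d}B$, and
$$\pi^*\gamma+\tfrac rdH=\pi^*A+\tfrac12\pi^*Z.$$
This class is integral because each $\pi^*E_i$ is divisible by 2. Since $A\cdot Z=a+2b$ and $Z^2=-2(a+2b)$, its square is
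$$2(A+Z/2)^2=2m'+a+2b=m.\qquad∎$$

## 6. Rational classes

The dual lattice $L^*$ consists of the classes $D-\frac{D\cdot H}{d}H$ with $D\in H^2(X,\mathbb Z)$. The residue $D\cdot H\bmod d$ identifies $L^*/L$ with $\mathbb Z/d$.

An indefinite even lattice splits off a hyperbolic plane $U$ if its rank exceeds the number of generators of its discriminant group by at least 3 [N, Corollary 1.13.5]. Hence $L$ splits off $U\oplus U$.

Eichler's criterion [GHS, Proposition 3.3] therefore applies: two primitive vectors of $L^*$ with the same square and the same class in $L^*/L$ are related by a product of Eichler transvections. These transvections are unipotent and act trivially on $L^*/L$, so they lie in $\Gamma$. Thus:

> $(*)$ For primitive $\beta\in L^*$, the number $\mu(\beta)$ depends only on $\beta^2$ and the class of $\beta$ in $L^*/L$.

**Proposition 6.** *Every primitive vector $\beta_0\in L^*$ is good.*

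*Proof.* Write $\beta_0=D_0-\frac rdH$ with $D_0$ integral and $r=D_0\cdot H$. Put $m=D_0^2$. Since $K=(d-4)H$ is characteristic, $m\equiv dr\pmod2$. Take $N,\lambda,m'$ from Proposition 5, and fix $\delta>0$.

**Choice of a class.** Write the K3 lattice as $U\oplus U'\oplus\Lambda_0$. Here $U$ and $U'$ are hyperbolic planes with standard isotropic bases $p,q$ and $p',q'$, and $\Lambda_0$ is even unimodular of signature $(1,17)$. The rank of $N$ is at most half that of $\Lambda_0$, so $N$ embeds primitively in $\Lambda_0$ [N, Theorem 1.12.4].

By unimodularity, some $A_0\in\Lambda_0$ induces $\lambda$ on $N$. Choose $j\in\mathbb Z$ so that $A=A_0+p+jq$ has square $m'$. Let $T$ be the orthogonal complement of $N$ in the K3 lattice, and let $\gamma$ be the projection of $A$ to $T_{\mathbb Q}$. Then $\gamma\cdot q=1$ and $\gamma\perp U'$.

**Choice of a K3 surface.** The space $T_{\mathbb R}\cap U'^\perp$ has signature $(1,19-\rho)$. It contains a vector $v$ with $v^2>0$ and
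$$\frac{(\gamma\cdot v)^2}{v^2}<\max(\gamma^2,0)+\delta.$$
Indeed, take $v=\gamma$ if $\gamma^2>0$, take $v\perp\gamma$ if $\gamma^2<0$, and take $v=\gamma+\delta q$ if $\gamma^2=0$.

The orthogonal vectors $v$ and $p'+\delta q'$ span a positive plane in $T_{\mathbb R}$. The projections of $\gamma$ and $p'$ to it have squares $(\gamma\cdot v)^2/v^2$ and $\delta/2$. Perturb it to a positive plane $P\subset T_{\mathbb R}$ that is orthogonal to no nonzero vector of $T$.

By surjectivity of the period map [Hu], there is a marked K3 surface $S$ with $P_S=P$. It satisfies $NS(S)=N$ and
$$\nu_S(\gamma)<\max(\gamma^2,0)+\delta,\qquad\nu_S(p')<\delta.$$
The changes of marking in Proposition 5 preserve $P$, so they do not affect these inequalities. Take $Y,\pi,f$ from that proposition.

**Transfer to a smooth surface.** Pullback by $\pi$ preserves Hodge types and multiplies intersection numbers by $k$. Hence $\nu_Y(\pi^*x)=k\,\nu_S(x)$. By the projection formula, $\pi^*T$ is orthogonal to every curve in $Y$.

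By Lemma 4, the four integral classes
$$\pi^*\gamma+\tfrac rdH,\qquad\pi^*q,\qquad\pi^*p',\qquad\pi^*q'$$
come from $H^2(X_0,\mathbb Z)$. Choose preimages and restrict them to $X_t$ for large $t$. After marking $X_t$, we obtain integral classes $D,\bar q,\bar p',\bar q'$ on $X$.

By Lemma 3, $D\cdot H=r$, $D^2=m$, and $\bar q,\bar p',\bar q'\in L$. So $\beta=D-\frac rdH\in L^*$ has the same square and the same class in $L^*/L$ as $\beta_0$. The same lemma gives $\beta^2=k\gamma^2$, $\beta\cdot\bar q=k$, and
$$\nu_{X_t}(\beta)<\max(\beta_0^2,0)+2\delta,\qquad\nu_{X_t}(\bar p')<2\delta.\tag{6}$$

**Primitivity.** If $k=1$, then $\beta$ is primitive in $L^*$ because $\beta\cdot\bar q=1$.

Suppose $k=2$, so that $d$ is odd. The vector $\bar p'$ is nonzero because $\bar p'\cdot\bar q'=2$. Let $z$ be the primitive vector of $L$ of which $\bar p'$ is a positive multiple. Then
$$z^2=z\cdot\beta=z\cdot\bar q=0,\qquad\nu_{X_t}(z)<2\delta.$$
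The vectors $\beta$ and $\beta+z$ have the same square and the same class in $L^*/L$. Both pair to 2 with $\bar q$, so each is either primitive or divisible by 2 in $L^*$. If both were divisible by 2, then $z/2$ would have order 2 in $L^*/L\cong\mathbb Z/d$, which is impossible. So one of them is primitive.

In either case, $(*)$, (6) and the triangle inequality for $\sqrt{\nu_{X_t}}$ give
$$\sqrt{\mu(\beta_0)}\le\sqrt{\max(\beta_0^2,0)+2\delta}+\sqrt{2\delta}.$$
Letting $\delta\to0$ shows that $\beta_0$ is good. ∎

**Proof of Theorem A.** By Propositions 2 and 6 and homogeneity, every vector of $L_{\mathbb R}$ is good. If $\alpha^2>0$ and $\alpha\cdot K\neq0$, write $\alpha=sH+\beta$ with $s\neq0$ and $\beta\in L_{\mathbb R}$, and apply Lemma 1. The opposite inclusion is (1). ∎
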